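\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\wT}{\widetilde{T}}

\title{Quantum formality of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Formality, quantum Massey products, Gromov--Witten theory, Deligne--Mumford operad, $dd^c$-lemma.}

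\begin{document}

\begin{abstract}
We prove a quantum version of the theorem of Deligne, Griffiths, Morgan and Sullivan: in the de Rham model, the chain-level genus zero Gromov--Witten theory of any compact K\"ahler manifold is formal as an algebra over the chains of the Deligne--Mumford operad. No positivity or unobstructedness is assumed. It follows that the quantum $A_\infty$-algebra has a minimal model given by a universal formula in the Gromov--Witten invariants, with $m_k=0$ unless $k\equiv 2 \bmod 4$. In particular, the quantum Massey products of order three, four and five vanish. The main step is the construction of virtual currents of pure Hodge type that are strictly compatible with gluing.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Formality and quantum Massey products}
Deligne, Griffiths, Morgan and Sullivan \cite{DGMS} proved that the de Rham algebra of a compact K\"ahler manifold is formal, so that its Massey products vanish. The quantum product also has a chain-level refinement. It is an $A_\infty$-algebra whose operation $m_k$ counts rational curves with $k+1$ marked points in cyclic order on a circle. The resulting \emph{quantum Massey products} were introduced by Fukaya \cite{Fu97} and by Ruan and Tian \cite{RT}.

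The expectation that K\"ahler manifolds remain formal after quantization goes back to \cite{RT}, see \cite[Section~1.3]{EL}. Evans and Lekili \cite{EL} refuted its literal form: the quantum $A_\infty$-algebra of a toric Fano manifold is not formal when its quantum cohomology is not semisimple. To our knowledge, three questions have remained open. Do the triple quantum Massey products of a K\"ahler manifold vanish? Does any formality theorem survive quantization? Can the quantum $A_\infty$-algebra be computed from Gromov--Witten invariants?

\subsection*{Formality over the Deligne--Mumford operad}
We answer all three questions positively. The key is to let all chains on the spaces $\overline{\mathcal M}_{0,k+1}$ act, rather than only the real cells which define the $m_k$. Let $X$ be any compact K\"ahler manifold.
\begin{itemize}
\item The chain-level genus zero Gromov--Witten theory of $X$ is formal (Theorem~\ref{thm:formal}).
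\item There are classes $\mu_k\in H_{k-2}(\overline{\mathcal M}_{0,k+1};\R)$, independent of $X$ and zero unless $k\equiv2\bmod4$, whose Gromov--Witten operations form a minimal model of the quantum $A_\infty$-algebra of $X$ (Theorem~\ref{thm:model}).
\item The quantum Massey products of $X$ of order $3$, $4$ and $5$ vanish (Corollary~\ref{cor:massey}).
\end{itemize}
Any failure of $A_\infty$-formality therefore comes from the position of the associahedra inside the moduli spaces of curves, and cannot occur before arity six.

We work in the de Rham model. The Cauchy--Riemann equation of the given complex structure is perturbed in finite-dimensional families, and one integrates against Thom forms, following the method of \cite{Ru,Fu10,FOOO}. We set this up in Section~\ref{sec:algebra} and prove that the result does not depend on the perturbations. All our statements refer to this model. We do not construct a comparison with the Morse and Floer models for generic almost complex structures used in \cite{RT,EL}.

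\subsection*{Virtual currents of pure type}
The chain operad of the Deligne--Mumford spaces is formal by Guill\'en Santos, Navarro, Pascual and Roig \cite{GNPR}. Chuang and Tseng \cite{CT} use the $dd^c$-lemma to build a homotopy coherent lift from the Gromov--Witten \emph{classes}. Our question is whether the structure defined by the moduli spaces of maps contains anything beyond these classes. For general symplectic manifolds, where chain-level theories in all genera are constructed in \cite{HH}, it does: it contains the classical Massey products. For the hypercommutative algebras that come from Batalin--Vilkovisky operators on K\"ahler and Calabi--Yau manifolds, formality is due to Cirici and Horel \cite{CH}.

The difficulty is that perturbations use cut-off functions, which destroy Hodge types. Holomorphic Kuranishi charts exist locally, as in Siebert's work \cite{Si}, but they have to be patched compatibly with all gluing maps. We use perturbations that amount to allowing simple poles at finitely many distinct points of the curve. We then regard a cut-off function as a degenerate Hermitian metric on the space of residues, and take the Thom form of its Chern connection. This form has type $(1,1)$, and its singularities disappear after integration. The argument of \cite{DGMS} can then be applied to the operad and the algebra together.

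\medskip
\paragraph{\bf Layout.} Section~\ref{sec:operad} introduces a chain model of the Deligne--Mumford operad and the classes $\mu_k$. Section~\ref{sec:algebra} defines its action on forms on $X$. Section~\ref{sec:pure} replaces this action by one of pure type. Section~\ref{sec:formal} proves the main theorems.

\medskip
\paragraph{\bf Conventions.} The manifold $X$ is connected, of complex dimension $n$, with K\"ahler form $\omega$. Forms and cohomology are real, and are complexified when we speak of types. We put $d^c=i(\db-\partial)$. If a complex $V$ satisfies the $dd^c$-lemma and $V^\circ=\ker d^c$, then by \cite[Sections~5--6]{DGMS} the maps
\begin{equation}\label{eq:zigzag}
(V,d)\longleftarrow (V^\circ,d)\longrightarrow (H(V,d^c),0)
\end{equation}
are quasi-isomorphisms. We write $M_k=\overline{\mathcal M}_{0,k+1}$, with output $x_0$ and inputs $x_1,\dots,x_k$. Operads have components in arities $k\geq2$. The \emph{special points} of a curve are its nodes and the points $x_i$.

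The Novikov ring $\Lambda$ consists of the real series $\sum a_\beta q^\beta$, where $\beta$ runs over the monoid generated by the classes of rational curves and $\deg q^\beta=2c_1(\beta)$. Its quotient $\Lambda_N$ by the terms with $\omega(\beta)>N$ is finite-dimensional by Gromov compactness. A structure \emph{of level $N$} has coefficients in $\Lambda_N$, and has operations and relations in arities at most $N$ only.

\section{Chains on the Deligne--Mumford operad}\label{sec:operad}

The map from stable maps to stable curves is not a submersion at the boundary, so direct images of smooth forms need not be smooth. In this section we enlarge the de Rham complex to contain them, without changing its Hodge theory. The estimates are elementary cases of the conormal calculus \cite{Me}.

\subsection{Tame forms}
Let $M$ be a complex manifold with a simple normal crossing divisor, given by $t_1\cdots t_m=0$ in small local coordinates $(t,s)$. We write forms on its complement in the coframe $d\log t_i$, $d\log\bar t_i$, $ds$, $d\bar s$, and we differentiate coefficients with the dual vector fields. A form is \emph{bounded} if its coefficients and all their derivatives are locally bounded on $M$. It is \emph{negligible along $t_i=0$} if they are locally $O(|\log|t_i||^{-r})$ for every $r$.

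\begin{definition}[Tame form]
A bounded form $\eta$ is \emph{tame} if, for each $i$, there is a bounded form $R_i\eta$, involving neither $t_i$ nor its differentials, such that $\eta-R_i\eta$ is negligible along $t_i=0$.
\end{definition}

The \emph{restriction} $R_i\eta$ is the limit of $\eta$ as $t_i\to0$. It is tame, and the $R_i$ commute. In logarithmic coordinates, the projections to $\{t_i=0\}$ given by two coordinate systems differ by $O(t_i)$, so these notions are intrinsic. For compact $M$, the above estimates make the tame forms a Fr\'echet space $\cA(M)$. It contains the smooth forms $\Omega(M)$ and is stable under products, $\partial$ and $\db$. On a product with a smooth manifold, the additional coordinates are treated like $s$.

Let $\kappa$ be a radial cut-off function equal to $1$ near $0$. For $\eta$ with compact support in a chart, expanding $\prod_i\big(\kappa(t_i)R_i+(1-\kappa(t_i)R_i)\big)$ gives
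\begin{equation}\label{eq:dec}
\eta=\sum_{J\subset\{1,\dots,m\}}\eta_J\prod_{i\notin J}\kappa(t_i).
\end{equation}
Here $\eta_J$ involves only $s$ and the $t_j$ with $j\in J$, and is negligible along each of these $t_j=0$. Taking geometric means of the estimates shows that $\eta_J$ is a Schwartz form in $(\log t_J,s)$. Standard facts on Schwartz spaces now apply: exterior products span a dense subspace of $\cA(M\times M')$, and continuous functionals can be applied to the two factors one at a time, in either order.

\begin{lemma}\label{lem:dolb}
The inclusion $\Omega(M)\subset\cA(M)$ induces isomorphisms on the cohomology of $\db$, of $\partial$ and of $d$.
\end{lemma}

\begin{proof}
By conjugation and the Fr\"olicher spectral sequence, it suffices to treat $\db$. The sheaves of tame forms are fine. A $\db$-closed tame $(p,0)$-form has bounded holomorphic coefficients, and those of $d\log t_i$ vanish on $t_i=0$. It is therefore a holomorphic form on $M$.

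For local exactness, we use the usual induction on the antiholomorphic differentials. It requires a one-variable solution operator that preserves tameness. In a variable $s$, this is the Cauchy transform. In a variable $t$, a coefficient $g$ of $d\log\bar t$ is negligible along $t=0$, and after a cut-off it is Schwartz in $\log t$. The Cauchy transform of $g/\bar t$, minus its value at $0$, is
\[
Pg(t)=\frac1\pi\int_{\C^*}\frac{g(tz)}{1-z}\,\frac{d^2z}{|z|^2},\qquad\text{and}\qquad \bar t\,\partial_{\bar t}Pg=g .
\]
The region $|z|\le|t|^{-1/2}$ contributes $O(|\log|t||^{-r})$ for all $r$, and its complement contributes $O(|t|^{1/2})$. The operator $P$ commutes with our derivatives and with restriction in the other variables, and it preserves decay in them. So $Pg$ is negligible along $t=0$ and has the required behaviour along the other components.
\end{proof}

A map $\Phi\colon\C^E\times\C^l\to\C^m\times\C^l$ is \emph{monomial} if it is the identity on $\C^l$ and $t_i=\prod_{e\in E_i}t_e$, for a partition of $E$ into non-empty sets $E_i$. It is a holomorphic submersion off the divisor, where fibre integration $\Phi_*$ is therefore defined.

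\begin{lemma}\label{lem:push}
The map $\Phi_*$ sends compactly supported tame forms continuously to tame forms, and
\[
R_i\,\Phi_*\eta=\sum_{e\in E_i}(\Phi|_{t_e=0})_*R_e\eta .
\]
\end{lemma}

\begin{proof}
By composition, it suffices to treat $t=t_1t_2$, with the other variables as parameters. Apply \eqref{eq:dec} in $t_1,t_2$. The term $J=\emptyset$ has no differentials along the fibres, so it contributes zero. The term $J=\{1,2\}$ contributes a Schwartz form, since $\Phi$ is linear in logarithmic coordinates. The term $J=\{1\}$ contributes $\int_{t_1}\kappa(t/t_1)\eta_{\{1\}}$. This differs from $\int_{t_1}\eta_{\{1\}}=\int_{t_1}R_2\eta$ by an integral over $|t_1|\le \mathrm{const}\cdot|t|$, which is negligible. The term $J=\{2\}$ is symmetric.
\end{proof}

\subsection{The operad of tame currents}

\begin{definition}[Tame currents]
Let $\cO(k)$ be the continuous dual of $\cA(M_k)$, taken with respect to the boundary divisor. For $S_j\in\cO(k_j)$, the composite $S_1\circ_iS_2$ restricts a form to the corresponding divisor $M_{k_1}\times M_{k_2}$ and applies $S_1\otimes S_2$.
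\end{definition}

This defines an operad $\cO$ on which $d$ and $d^c$ act by derivations.

\begin{proposition}\label{prop:operad}
The homology of $\cO$ is the operad $\{H_\bullet(M_k)\}$, and each $\cO(k)$ satisfies the $dd^c$-lemma.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dolb}, the operators $\partial,\db,d$ on $\cA(M_k)$ have finite-dimensional cohomology, hence closed range. So taking cohomology commutes with duality, and the map from $\cO(k)$ to ordinary currents is an isomorphism on all three cohomologies. The same holds for the inclusion of smooth forms into currents. By \cite[Proposition~5.17]{DGMS}, the $dd^c$-lemma for a bounded double complex means that both spectral sequences degenerate at $E_1$ and induce opposite filtrations. It therefore passes from $\Omega(M_k)$ to $\cO(k)$.
\end{proof}

\subsection{Associahedra and the universal classes}
Let $\K_k\subset M_k$ be the closure of the locus where $x_0,\dots,x_k$ lie on a circle in this cyclic order. It is the associahedron, and in suitable coordinates it is given by $t_i\geq0$ and $s$ real. The top-degree part of a tame form on $\K_k$ is negligible along every face. Hence integration over $\K_k$ defines an element of $\cO(k)$, and Stokes' formula holds by exhaustion with the sets $t_i\geq\delta$. With their standard orientations, the $\K_k$ thus satisfy Stasheff's relations in $\cO$.

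For a dg operad $\mathcal P$, the solutions of Stasheff's relations are the Maurer--Cartan elements of the convolution dg Lie algebra $\fg_{\mathcal P}$, which is the product of the $\mathcal P(k)$ shifted by $k-1$, see \cite[Sections~6.4 and~9.2]{LV}. It is complete for the filtration by arity. We use two standard facts. A quasi-isomorphism of operads induces a bijection on gauge classes of Maurer--Cartan elements, by the Goldman--Millson theorem \cite{DR}. Gauge equivalent elements define \emph{isotopic} $A_\infty$-structures on any $\mathcal P$-algebra, that is, structures related by an $A_\infty$-morphism whose linear part is the identity \cite{DSV}.

\begin{proposition}\label{prop:mu}
The element $\K=(\K_k)$ is gauge equivalent in $\fg_\cO$ to a Maurer--Cartan element $\K'$ of $\fg_{\cO^\circ}$ with the following property. The images
\[
\mu_k\in H(\cO(k),d^c)\cong H_\bullet(M_k)
\]
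of the $\K'_k$ vanish unless $k\equiv2\bmod4$, and $\mu_2$ is the class of the point.
\end{proposition}

\begin{proof}
Complex conjugation of the spaces $M_k$ acts on the operad $\cO$. It fixes $\K$, commutes with $d$ and anticommutes with $d^c$. Hence the quasi-isomorphisms \eqref{eq:zigzag} for $\cO$ are equivariant, and they remain quasi-isomorphisms on invariants. The Goldman--Millson theorem gives an invariant $\K'$, so $\mu_k$ is an invariant class of degree $k-2$. The ring $H^\bullet(M_k)$ is generated by the classes of the boundary divisors \cite{Ke}, which conjugation multiplies by $-1$. The invariant homology therefore lies in degrees divisible by $4$. Finally, gauge equivalence does not change the component in $\cO(2)=\R$.
\end{proof}

We fix these classes $\mu_k$ once and for all.

\section{The quantum cochain algebra}\label{sec:algebra}

We now define the action of $\cO$ on forms on $X$. The perturbations are of the usual kind \cite{FO,Ru}, and need not be holomorphic in any sense. Since the complex structure is integrable, the nodes can be handled by Laurent expansion, as in \cite{Si,RRS}.

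\subsection{Germs along the moduli space}
For $k\geq1$ and $\beta\ne0$, let $Z=Z_{k,\beta}$ be the compact separated stack of genus zero stable maps of class $\beta$ with $k+1$ marked points. Fix $p=(C,x,u)\in Z$. Make $C$ stable by adding auxiliary points $y_i$ at which $u$ is transverse to germs of complex hypersurfaces $D_i$. Let $\cC\to B$ be the universal curve over a small neighbourhood of $(C,x,y)$.

The \emph{chart} at $p$ is the space of pairs $(b,v)$ close to $p$, where $b\in B$, the map $v\colon C_b\to X$ is continuous and $C^1$ away from the special points, and $v(y_i)\in D_i$. The topology is that of uniform convergence, together with $C^1$ convergence on compact sets without special points. The holomorphic pairs form an \'etale chart of $Z$.

A \emph{probe} is given by a non-special point $y\in C$ and a germ of a real codimension two submanifold $D\subset X$ which meets $u$ transversally at $y$. For $(b,v)$ near $p$, there is a unique $y'\in C_b$ near $y$ with $v(y')\in D$. The value of the probe is $(y',v(y'))\in\cC\times X$.

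\begin{definition}[Smooth germ]
A germ at $p$ of a function on the chart is \emph{smooth} if it is a smooth function of $b$ and of the values of finitely many probes.
\end{definition}

The auxiliary points of one chart are probes for any other. So the notion is independent of the chart, and smooth germs form a sheaf on $Z$.

\begin{lemma}\label{lem:bump}
Every neighbourhood of $p$ in an \'etale chart of $Z$ carries a compactly supported non-negative section of this sheaf which is positive at $p$.
\end{lemma}

\begin{proof}
Put so many probes on the non-constant components that a holomorphic section of $u^*TX$ vanishing at all of them is zero. We claim that $b$ and these probes separate $p$ from the nearby holomorphic pairs. Otherwise there are holomorphic maps $v_j\neq u$ on $C$ which converge to $u$ and agree with it at the probe points. By Montel's theorem, a subsequence of their normalized differences from $u$ converges to a non-zero section vanishing at these points, a contradiction. Now take a bump function of $b$ and the probes with sufficiently small support, and extend it by zero.
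\end{proof}

We thus have cut-off functions and partitions of unity. By a partition of unity on $Z$ we mean finitely many charts with compactly supported sections $\chi_j$, such that the germs of the $\chi_j$ at all lifts of any point of $Z$ add up to $1$. This accounts for automorphisms.

\subsection{Perturbations}
A \emph{term} at $p$ is the germ of a rule of the form
\[
\lambda(b,v)(z)=\nu\big(z,v(z),\text{values of finitely many probes}\big)\in\Lambda^{0,1}T_z^*C_b\otimes T_{v(z)}X,
\]
where $z\in C_b\subset\cC$, and $\nu$ is smooth and vanishes for $z$ near the special points. Terms form a sheaf of modules over the smooth germs.

\begin{definition}[Perturbation system]
A \emph{perturbation} of $Z$ is a compactly supported section of the sheaf of terms over a separated representable \'etale map $Z^\sharp\to Z$. It gives finitely many non-zero terms $\lambda_\alpha$, $\alpha\in I$, at each $p\in Z$. It is \emph{regular} if their values span $H^1(C,u^*TX(-x_0))$ at every $p$.

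A \emph{perturbation system of level $N$} consists of regular perturbations of the $Z_{k,\beta}$, for $2\le k\le N$ and $0<\omega(\beta)\le N$, which are invariant under permutations of the inputs and satisfy the following condition. For every gluing map $Z_{k_1,\beta_1}\times_XZ_{k_2,\beta_2}\to Z_{k,\beta}$ with $k_1,k_2\geq2$, restrict the terms at $(p_1,p_2)$ to the maps whose domain keeps the node. Then the non-zero restrictions are exactly the terms at $p_1$ and at $p_2$, each extended by zero to the other side. The spaces $Z_{k,0}=M_k\times X$ carry no terms.
\end{definition}

Such systems exist, by Section~\ref{sec:pure}. Given $p$ with $k\geq2$, let $T$ be the set of solutions $(b,v,w)$ near $(p,0)$ of
\begin{equation}\label{eq:CR}
\db v=\sum_{\alpha\in I}w_\alpha\lambda_\alpha(b,v),\qquad w\in\C^I .
\end{equation}
Let $E$ be the set of nodes of $C$ with at least two of the points $x_i$ on each side. The forgetful map $\st\colon B\to M_k$ factors as a submersion $(t,s)\colon B\to\C^E\times\C^l$ followed by a monomial map. Here $t_e$ is a smoothing parameter of the node $e$, and the sets $E_i$ group the nodes that induce the same partition of the points $x_0,\dots,x_k$.

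\begin{lemma}\label{lem:chart}
If the $\lambda_\alpha$ span $H^1(C,u^*TX(-x_0))$, then $T$ is an oriented manifold of real dimension $2(n+c_1(\beta)+k-2+|I|)$, independently of the chart. The maps $b$, $w$, $\ev_i$ and all probes are smooth on it, and $(t,s,\ev_0)$ is a submersion. If the terms in $I'\subset I$ already span, then $(t,s,\ev_0,(w_\alpha)_{\alpha\notin I'})$ is a submersion.
\end{lemma}

\begin{proof}
Remove small neighbourhoods of the nodes, on which the terms vanish and which $u$ maps into coordinate balls. Let $\Sigma$ be the remaining bordered surface. In suitable coordinates on $B$, the curve $C_b$ is obtained by deforming $\Sigma$ with a Beltrami differential holomorphic in $b$, and attaching necks $\{zz'=t_e,\ |z|,|z'|\le1\}$. The Beltrami differential can be supported in any open set that meets all components.

A holomorphic map from a neck to $\C^n$ is uniquely of the form $a+F(z)+F'(z')$, with $F,F'$ holomorphic on the unit disc and zero at $0$. This is also true for $t_e=0$. So \eqref{eq:CR} is equivalent to the same equation on $\Sigma$, together with the conditions
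\[
v(z)=a+F(z)+F'(t_e/z)\qquad\text{on } |z|=1,
\]
and the symmetric conditions on $|z'|=1$. We take $v|_\Sigma,F,F'$ of H\"older class $C^{1,1/2}$.

At first, treat the values of the probes as free parameters, and drop the conditions $v(y_i)\in D_i$. This gives a smooth equation on a Banach manifold. Its linearization in $(v,a,F,F')$ is a \v Cech--Dolbeault complex for $u^*TX$. Once $w$, or only its part indexed by $I'$, is included, the linearization is surjective, even on the variations that vanish at $x_0$. The solutions thus form a manifold, on which $b$, the parameters, $v(x_0)$ and the remaining $w_\alpha$ define a submersion. By elliptic regularity, $v(z)$ is smooth in the solution and in the interior point $z\in\Sigma$.

Now impose the finitely many missing equations: $v(y_i)\in D_i$, and the parameters are the values of the probes. At $w=0$, we can vary the parameters alone, and we can move the auxiliary points along $C$ with $u$ fixed. Since $u$ is transverse to all the submanifolds involved, the linearization of the missing equations is surjective on these variations. The differentials of $t,s,\ev_0,w$ vanish on them. So $T$ is a manifold and the submersion properties persist. Its dimension is given by Riemann--Roch.

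By Cauchy's formula, a family of solutions is smooth exactly when $b$, $w$, and $v$ away from the nodes are smooth. This condition does not depend on the chart. At the points with $w=0$, the linearized equations are complex linear after elimination of the parameters, which orients $T$.
\end{proof}

\subsection{The operations}
Fix a perturbation system of level $N$, and a $2$-form $\tau$ on $\C$ of integral $1$ supported in $|w|\le\varepsilon$. Choose a partition of unity $\chi_j$ on $Z_{k,\beta}$, with corresponding manifolds $T_j$. For $a_i\in\Omega(X)$, put
\begin{equation}\label{eq:Q}
Q_{k,\beta}(a_1,\dots,a_k)=\sum_j(\st,\ev_0)_*\Big(\chi_j\bigwedge_{\alpha}\tau(w_\alpha)\wedge\ev_1^*a_1\wedge\dots\wedge\ev_k^*a_k\Big).
\end{equation}
For small $\varepsilon$, the $j$th integrand has compact support in $T_j$. Lemmas~\ref{lem:chart} and~\ref{lem:push} show that $Q_{k,\beta}$ is a continuous multilinear map to $\cA(M_k\times X)$. For $\beta=0$, we use the charts $B\times X$ with $B\subset M_k$, so that $Q_{k,0}$ is the wedge product. We let $S\in\cO(k)$ act by
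\[
m(S)=\sum_\beta q^\beta\,(S\otimes\mathrm{id})\,Q_{k,\beta}.
\]

\begin{proposition}\label{prop:action}
For small $\varepsilon$, these operations make $A=\Omega(X)\otimes\Lambda_N$ an $\cO$-algebra of level $N$. The algebras given by any two choices are connected by quasi-isomorphisms of such algebras which induce the identity on cohomology.
\end{proposition}

\begin{proof}
As $\varepsilon\to0$, the supports of the integrands shrink to $Z$. So any finite set of identities between germs along compact subsets of $Z$ holds on these supports for small $\varepsilon$, independently of the $a_i$. Near a common point of two charts, the manifolds $T$ differ only by factors $\C$ belonging to terms that vanish there, and $\tau$ integrates to $1$ over these factors. The usual argument with the product of two partitions of unity now shows that \eqref{eq:Q} is independent of the partition, and that the terms containing $d\chi_j$ cancel. Hence $Q_{k,\beta}$ is an equivariant chain map.

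Consider a divisor $M_{k_1}\times M_{k_2}\subset M_k$. By Lemma~\ref{lem:push}, the restriction of $Q_{k,\beta}$ to it is the sum of the corresponding fibre integrals over the submanifolds $\{t_e=0\}\subset T_j$, where $e$ runs over the nodes inducing this partition. A stable map with a choice of such a node is a point of
\[
\coprod_{\beta_1+\beta_2=\beta}Z_{k_1,\beta_1}\times_XZ_{k_2,\beta_2},
\]
and the $\chi_j$ restrict to a partition of unity on this stack. By the gluing condition, $\{t_e=0\}$ is locally the fibre product $T'\times_XT''$ of the manifolds for the two sides, up to factors $\C$ as above. The orientations agree, as both are complex along $w=0$. We may replace the restricted partition of unity by the product of partitions for the two sides. Since $\ev_0\colon T''\to X$ is a submersion, Fubini's theorem gives
\[
Q_{k,\beta}|_{M_{k_1}\times M_{k_2}}=\sum_{\beta_1+\beta_2=\beta}Q_{k_1,\beta_1}\circ_iQ_{k_2,\beta_2}.
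\]
Applying $S_1\otimes S_2$ yields $m(S_1\circ_iS_2)=m(S_1)\circ_im(S_2)$.

The same construction works with a parameter $\sigma\in[0,1]$. It gives an algebra structure on $\Omega([0,1]\times X)\otimes\Lambda_N$, whose restrictions to $\sigma=0,1$ are quasi-isomorphisms of algebras. To compare $\tau$ with $\tau'$, use the closed form $\tau+d(\sigma\eta)$, where $d\eta=\tau'-\tau$ and $\eta$ has small support. This also allows us to shrink $\varepsilon$. To compare two systems, use the union of the terms $(1-\sigma)\lambda_\alpha$ and $\sigma\lambda'_\alpha$, which is regular for every $\sigma$.
\end{proof}

On cohomology, \eqref{eq:Q} is the usual de Rham description of the genus zero Gromov--Witten classes \cite{Ru,FOOO}. We denote the operation of $\mu\in H_\bullet(M_k)$ on $H^\bullet(X)\otimes\Lambda$ by $\GW(\mu)$.

\begin{definition}[Quantum $A_\infty$-algebra]
The \emph{quantum $A_\infty$-algebra of level $N$} is $A$ with the operations $m_1=d$ and $m_k=m(\K_k)$.
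\end{definition}

Its part $\beta=0$ is the de Rham algebra. When $TX$ is globally generated, the empty perturbation is regular, and the $m_k$ are plain integrals over spaces of stable maps with marked points on a circle.

\section{A model of pure Hodge type}\label{sec:pure}

In this section, we construct a perturbation system whose terms are holomorphic up to real weights. We then correct the Thom forms to compensate for the weights. The level $N$ is fixed.

\subsection{Tripods}
Choose $L$ with the following property. For every stable map with $k\le N$ and $\omega(\beta)\le N$, a holomorphic section of $K_C(x_0)\otimes u^*T^*X$ on a component of $C$ vanishes identically if it has $L$ zeros. Here $K_C$ is the dualizing sheaf. Such an $L$ exists. Indeed, the number of special points is bounded, and curvature decreases in subbundles, so the degree of a line subbundle of $u^*T^*X$ is at most a constant times $\omega(\beta)$.

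\begin{definition}[Tripod]
A \emph{type} $\fa$ consists of a holomorphic map $\varphi\colon O\to\C^n$, which is a coordinate system on each component of an open set $O\subset X$, and three numbers $\gamma_0,\gamma_1,\gamma_\infty$. A \emph{tripod} of type $\fa$ on $(C,x,u)$ is a triple of distinct non-special points $y_0,y_1,y_\infty$ of one component, such that $\varphi^1\circ u-\gamma_i$ has a simple zero at $y_i$.
\end{definition}

Stable maps with a tripod of type $\fa$ form a stack $Z^\fa$, and $Z^\fa\to Z$ is separated, representable and \'etale.

\begin{proposition}\label{prop:tripods}
There are finitely many types $\fa$, and compactly supported sections $g$ of the sheaves of real smooth germs on the $Z^\fa_{k,\beta}$, for $1\le k\le N$ and $0<\omega(\beta)\le N$, which are invariant under permutations of the inputs and have the following properties.
\begin{enumerate}
\item Suppose that a node has marked points on both sides. On the maps whose domain keeps this node, the germ $g$ at a tripod is the germ $g$ for the side that contains the tripod.
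\item Distinct tripods with $g\geq1$ on the same stable map are disjoint.
\item Every non-constant component of every stable map carries at least $L$ tripods with $g>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $k+\omega(\beta)$. A new type is given $g=0$ on the spaces already treated. Let $\partial Z\subset Z$ be the closed set of maps with a node as in (1).

\smallskip
\emph{Step 1: extension from the boundary.} Fix a tripod on $p\in\partial Z$, and trivialize $\cC$ smoothly away from the nodes. For each node $e$ as in (1), the induction prescribes a function $G_e$ of $b\in\{t_e=0\}$ and of the values of some probes. On maps with two such nodes $e,e'$, the functions $G_e$ and $G_{e'}$ agree. Indeed, by (1) for the smaller spaces, both equal the germ $g$ of that one of the three pieces which contains the tripod.

For a non-empty set $J$ of such nodes, let $G_J$ be obtained from $G_e$, $e\in J$, by setting $t_J=0$ in the argument $b$. As a germ on the chart, it does not depend on $e$. This is because any pair $(b,v)$ near $p$ can be modified inside the necks to a pair with $t_J=0$ and the same values of the probes. So $\sum_{J\neq\emptyset}(-1)^{|J|+1}G_J$ is a local extension of all the $G_e$.

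The prescribed germs have compact support. We patch the local extensions using Lemma~\ref{lem:bump}, and average over permutations. This gives (1).

\smallskip
\emph{Step 2: disjointness.} Properties (2) and (3) involve only the values of $g$, and they hold on $\partial Z$ by induction. The pairs of tripods with $g\geq1$ on a common map form a compact set. In it, equality is an open condition and having a common point is a closed one. So (2) fails on a compact subset of $Z\setminus\partial Z$. Multiply $g$ by an invariant cut-off function with values in $[0,1]$, which vanishes on this subset and equals $1$ near $\partial Z$. Now (1) and (2) hold. Property (3) is open, so it fails on a compact set $Y$ disjoint from $\partial Z$.

\smallskip
\emph{Step 3: new tripods.} Given $\varphi$, a \emph{sheet} is a closed disc in $C$, without special points, which $\varphi^1\circ u$ maps biholomorphically onto the closed unit disc. Sheets persist under small deformations, and two sheets are equal or disjoint. For any stable map, there is a $\varphi$ for which each non-constant component contains a sheet. To find it, choose immersion points with distinct images, and use rescaled coordinates on disjoint balls around these images.

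So $Y$ is a finite union of compact sets $Y'$, on each of which a single $\varphi$ has this property. We treat these sets one after the other, and we call \emph{old} the tripods that already have $g\geq1$. For a type $\fa$ with this $\varphi$, let $U_\fa\subset Z^\fa$ be the set of tripods over $Z\setminus\partial Z$ which lie in a sheet and are disjoint from the old tripods. It is open and invariant.

A map $p\in Y'$ carries finitely many old tripods. Hence there are a compact neighbourhood $Y_p$ of $p$ and a non-empty open subset $W_p$ of the unit disc with the following property. If $\gamma_0,\gamma_1,\gamma_\infty\in W_p$ are distinct, then every non-constant component of every map in $Y_p$ carries a tripod from $U_\fa$.

Cover $Y'$ by finitely many $Y_p$. For each of them choose $L$ new types with values in $W_p$, so that all the values chosen for $Y'$ are pairwise distinct. By Lemma~\ref{lem:bump} and compactness, each such type has an invariant $g$ with compact support in $U_\fa$, which exceeds $1$ at some tripod on each non-constant component of each map in $Y_p$. New tripods of different types are disjoint, because $\varphi^1\circ u$ takes different values on them. Distinct new tripods of the same type lie in different sheets. So (1) and (2) are preserved, and (3) now holds on $Y'$.
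\end{proof}

\subsection{Holomorphic thickenings}
A tripod $\alpha$ defines a map $z_\alpha\colon C\to\mathbb P^1$ of degree one with $z_\alpha(y_i)=i$. It does so on nearby curves as well, since its points are probes. Call $\alpha$ \emph{active} if $g_\alpha\geq1$. By compactness and (2), there is $\delta>0$ such that, for every active tripod, $\Delta_\alpha=\{|z_\alpha|\le2\delta\}$ is a disc without special points which $u$ maps into $O$. We can also arrange that, on each curve, these discs are disjoint from one another and from the points $y_1,y_\infty$ of all active tripods.

Let $\zeta$ be a smooth function on $\C$ which is $0$ near $0$ and $1/z$ for $|z|\geq\delta$. Let $\psi$ be a smooth function on $\R$ which is zero on $(-\infty,1]$ and positive elsewhere. For $i=(\alpha,j)$ with $1\le j\le n$, put
\[
\theta_i=\db(\zeta\circ z_\alpha)\otimes\frac{\partial}{\partial\varphi^j},\qquad \rho_i=\psi(g_\alpha),\qquad\lambda_i=\rho_i\theta_i .
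\]

\begin{lemma}\label{lem:system}
The terms $\lambda_i$ form a perturbation system of level $N$.
\end{lemma}

\begin{proof}
The gluing condition follows from (1). For regularity, consider a section of $K_C(x_0)\otimes u^*T^*X$ which annihilates all the terms under Serre duality. By the residue formula, it vanishes at the point $y_0$ of every tripod with $g>1$. By (2) and (3), it vanishes on all non-constant components. Its restriction to a maximal tree $C'$ of constant components then consists of sections of $K_{C'}$ with at most one simple pole. Since $C'$ has genus zero, these vanish.
\end{proof}

At $p\in Z$, let $I$ be the set of pairs $(\alpha,j)$ with $\alpha$ active. We use the chart whose auxiliary points are the points of the active tripods. Let $\wT$ be the manifold of solutions of the equation without weights,
\[
\db v=\sum_{i\in I}\xi_i\theta_i,\qquad\xi\in\C^I .
\]
The manifold of solutions of \eqref{eq:CR} is then
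\[
T=\{\xi_i=\rho_iw_i\text{ for all } i\}\subset\wT\times\C^I .
\]

\begin{lemma}\label{lem:holo}
The manifold $\wT$ has a complex structure for which $b$, $\xi$ and the $\ev_i$ are holomorphic. For $p'\in Z$ near $p$, the manifold $\wT$ of $p'$ is the complex submanifold on which the $\xi_i$ of the tripods that are no longer active vanish. For $e\in E$, the submanifold $\{t_e=0\}$ is the fibre product over $X$ of the complex manifolds of the two sides.
\end{lemma}

\begin{proof}
Repeat the proof of Lemma~\ref{lem:chart}, removing from $\Sigma$ also the discs $\Delta_\alpha$ of the central curve, and supporting the Beltrami differential away from them. On $\Delta_\alpha$, the equation says that $F_\alpha=\varphi\circ v-\xi_\alpha\,\zeta(z_\alpha)$ is holomorphic, where $\xi_\alpha\in\C^n$. We take $F_\alpha$ as an unknown. The equation on $\Sigma$ is now the unperturbed one, and the new matching condition is
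\[
\varphi\circ v=F_\alpha+\xi_\alpha/z_\alpha\qquad\text{on }\partial\Delta_\alpha .
\]
The function $z_\alpha$ is a cross-ratio on $\cC$, so it is holomorphic in $b$ at each point of $\partial\Delta_\alpha$. The conditions at the auxiliary points are $F_\alpha^1(y_0)=\gamma_0$ and $\varphi^1(v(y_i))=\gamma_i$ for $i=1,\infty$.

Thus all the equations are holomorphic on a complex Banach manifold, and the implicit function theorem gives the complex structure. A family of solutions is holomorphic exactly when $\xi$ and the family of pointed curves are holomorphic, and $v$ is holomorphic on the total space outside the annuli supporting the $\theta_i$. Transverse intersections with complex hypersurfaces vary holomorphically in such a family. This description, together with (1), proves the last two claims.
\end{proof}

\subsection{Thom forms of type $(1,1)$}
Let $f(w)$ be a smooth function of $|w|$ which is $0$ near $0$ and $1$ for $|w|\geq\varepsilon$. We take $\tau=\frac1{2\pi}df\wedge d\arg w$. For $h>0$, put $r_i=\rho_i+h$ and $f_i=f(\xi_i/r_i)$. On $[0,1]\times\wT$, with first coordinate $\sigma$, define
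\[
V_h=\bigwedge_{i\in I}\tau_i,\qquad
\tau_i=\frac1{2\pi}\,d\big(f_i\,d\arg\xi_i+\sigma(1-f_i)\,d^c\log r_i\big).
\]
This is a smooth closed form, supported where $|\xi_i|\le\varepsilon r_i$ for all $i$. At $\sigma=0$, the form $\tau_i$ is the pull-back of $\tau$ by $\xi_i/r_i$. Since $\xi_i$ is holomorphic, we have $d\arg\xi_i=d^c\log|\xi_i|$. So at $\sigma=1$,
\begin{equation}\label{eq:type}
2\pi\tau_i=df_i\wedge d^c\log|\xi_i/r_i|+(1-f_i)\,dd^c\log r_i .
\end{equation}
This form has type $(1,1)$, because $f_i$ is a function of $\log|\xi_i/r_i|$.

\begin{lemma}\label{lem:limit}
Let $\Pi=(\sigma,t,s,\ev_0)$, let $\chi$ be a compactly supported smooth germ in the chart, and let $\varepsilon$ be small. For every smooth form $\eta$ on $[0,1]\times\wT$, the forms $\Pi_*(\chi V_h\wedge\eta)$ converge in $C^\infty$ as $h\to0$. The limit is a fibre integral over $[0,1]\times T$ of a smooth density supported where all $|w_i|\le\varepsilon$. The limit current $V$ has the following properties.
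\begin{enumerate}
\item At $\sigma=0$, it is the direct image of $\bigwedge\tau(w_i)$ under $T\to\wT$.
\item Near $p'\in Z$, it is the direct image of the current $V$ of $p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w_i=\xi_i/r_i$, we have $dw_i=(d\xi_i-w_i\,dr_i)/r_i$. Expanding $\tau_i$ therefore gives
\[
\tau_i=r_i^{-2}\,\Theta_i(w_i)\big|_{w_i=\xi_i/r_i}.
\]
Here $\Theta_i(w_i)$ is a polynomial in $\sigma$, $r_i$, $d\sigma$, $d\xi_i$, $d\bar\xi_i$, $d\rho_i$, $d^c\rho_i$ and $dd^c\rho_i$, whose coefficients are smooth functions of $w_i$ supported in $|w_i|\le\varepsilon$. The pole is exactly absorbed by the Jacobian of $w_i\mapsto r_iw_i$. With $\delta_0$ the Dirac function on $\C$, we get
\begin{equation}\label{eq:delta}
V_h=\int_{\C^I}\ \bigwedge_{i\in I}\delta_0(\xi_i-r_iw_i)\,\Theta_i(w_i)\,d^2w_i .
\end{equation}

Consider the map $\big(\Pi,(\xi_i-r_iw_i)_i\big)$ on $[0,1]\times\wT\times\C^I$. At $h=0$, it is a submersion along $[0,1]\times Z\times\{0\}$. Indeed, the components with $\rho_i\neq0$ are controlled by the $w_i$. The corresponding terms span, so the last claim of Lemma~\ref{lem:chart} applies to $\Pi$ and the other $\xi_i$. The map is thus a submersion on the support for small $\varepsilon$ and $h$. By \eqref{eq:delta}, the form $\Pi_*(\chi V_h\wedge\eta)$ is a fibre integral of a smooth density over the manifold $T_h=\{\xi_i=r_iw_i\}$. Both depend smoothly on $h\geq0$, and $T_0=T$. This proves the convergence.

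For $h>0$, the manifold $T_h$ is a graph over $\wT$, and at $\sigma=0$ the form $V_h$ corresponds to $\bigwedge\tau(w_i)$ on it. All orientations are complex along $Z$, so (1) follows in the limit.

If a tripod is not active at $p'$, then its $\rho_i$ vanish near $p'$. At $h=0$, each of its factors in \eqref{eq:delta} is the current of integration over $\{\xi_i=0\}$. By Lemma~\ref{lem:holo}, these equations cut out the complex submanifold $\wT$ of $p'$. Restriction to it commutes with $d^c$, which proves (2).
\end{proof}

\begin{theorem}[Pure model]\label{thm:pure}
The algebra of Proposition~\ref{prop:action} is connected, by quasi-isomorphisms of $\cO$-algebras of level $N$ inducing the identity on cohomology, to an algebra $A^{\mathrm{pure}}$ on the same complex whose maps $Q_{k,\beta}$ have bidegree $(-c_1(\beta),-c_1(\beta))$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:action}, we may use the system of Lemma~\ref{lem:system}. In \eqref{eq:Q}, replace integration over $T$ against $\bigwedge\tau(w_i)$ by integration over $\wT$ against $V$, and take the inputs in $\Omega([0,1]\times X)$.

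The proof of Proposition~\ref{prop:action} uses four properties of the local currents, and $V$ has all of them. It is closed, as a limit of closed forms. It has smooth direct images under $\Pi$, with supports shrinking to $Z$, by Lemma~\ref{lem:limit}. It agrees on overlaps of charts, by Lemma~\ref{lem:limit}(2). Finally, its restriction to $\{t_e=0\}$ is the product of the currents of the two sides. This last property holds for each $h>0$, by Lemma~\ref{lem:holo} and Proposition~\ref{prop:tripods}(1). It passes to the limit, together with Fubini's formula, because the convergence is $C^\infty$.

We obtain an algebra structure on $\Omega([0,1]\times X)\otimes\Lambda_N$. Its restriction to $\sigma=0$ is the original algebra, by Lemma~\ref{lem:limit}(1). Let $A^{\mathrm{pure}}$ be its restriction to $\sigma=1$. There $V_h$ has type $(|I|,|I|)$ by \eqref{eq:type}. The maps $\ev_i$ are holomorphic on $\wT$. Over the open stratum of $M_k$, the map $(\st,\ev_0)$ is a holomorphic submersion with fibres of complex dimension $c_1(\beta)+|I|$. Hence every summand of $Q_{k,\beta}$ has the stated bidegree, for $h>0$ and in the limit.
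\end{proof}

\section{Formality and Massey products}\label{sec:formal}

We now apply the $dd^c$-lemma to the pure model, first with all the operations and then with those of the associahedra.

\subsection{The formality theorem}
A quasi-isomorphism of pairs (operad, algebra) consists of a quasi-isomorphism of operads and a compatible quasi-isomorphism of algebras.

\begin{theorem}[Quantum formality]\label{thm:formal}
Let $X$ be a compact K\"ahler manifold. For every level $N$ and every perturbation system, the pair $(\cO,\,\Omega(X)\otimes\Lambda_N)$ is connected by quasi-isomorphisms to the pair
\[
\big(\{H_\bullet(M_k)\},\ H^\bullet(X)\otimes\Lambda_N\big)
\]
with the operations $\GW$. The quasi-isomorphisms of operads depend neither on $X$ nor on $N$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:pure}, we may take $A=A^{\mathrm{pure}}$. The maps $Q_{k,\beta}$ commute with $d$ and are bihomogeneous. So they commute with $\partial$ and $\db$, and hence with $d^c$. Therefore the action maps $\cO(k)\otimes A^{\otimes k}\to A$ commute with $d^c$. It follows that $A^\circ$ is an algebra over $\cO^\circ$, and that
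\[
(\cO,A)\longleftarrow(\cO^\circ,A^\circ)\longrightarrow\big(H(\cO,d^c),H(A,d^c)\big)
\]
are morphisms of pairs. They are quasi-isomorphisms by \eqref{eq:zigzag}, Proposition~\ref{prop:operad} and the $dd^c$-lemma on $X$. The last pair has zero differential. Taking $d$-cohomology in the diagram identifies it with the cohomology of the first pair, which is the pair in the statement.
\end{proof}

\subsection{The universal minimal model}

\begin{definition}[Minimal model]
A \emph{minimal model} of the quantum $A_\infty$-algebra is a $\Lambda$-linear $A_\infty$-structure on $H^\bullet(X)\otimes\Lambda$ with $m_1=0$ and with the following property. For every $N$, its reduction to level $N$ is connected to the quantum $A_\infty$-algebra of level $N$ by $A_\infty$-quasi-isomorphisms of level $N$, between complexes of the form $V\otimes\Lambda_N$, which induce the identity on cohomology.
\end{definition}

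\begin{theorem}\label{thm:model}
For every compact K\"ahler manifold $X$, the operations
\[
m_k=\GW(\mu_k),\qquad k\geq2,
\]
form a minimal model of the quantum $A_\infty$-algebra, and every other minimal model is isotopic to it. Here $m_2$ is the quantum product, and $m_k=0$ unless $k\equiv2\bmod4$.
\end{theorem}

\begin{proof}
Fix $N$ and take $A=A^{\mathrm{pure}}$. By Proposition~\ref{prop:mu}, the structures defined on $A$ by $\K$ and by $\K'$ are isotopic. Since $\K'$ lies in $\cO^\circ$, the maps $A\leftarrow A^\circ\to H(A,d^c)$ are strict quasi-isomorphisms for the structure defined by $\K'$. On the last complex, this structure is $\GW(\mu_k)$, by Theorem~\ref{thm:formal}. The classes $\mu_k$ do not depend on $N$, so we obtain a minimal model.

Consider two minimal models. By homotopy transfer \cite[Section~10.3]{LV}, the set $\mathcal I_N$ of isotopies between their reductions to level $N$ is not empty. It is a torsor under the group of self-isotopies, which is a unipotent real algebraic group of finite dimension. The images of the $\mathcal I_{N'}$ in $\mathcal I_N$, for $N'\geq N$, are cosets of a decreasing sequence of connected subgroups. This sequence stabilizes by dimension. The Mittag-Leffler condition thus holds, so $\varprojlim\mathcal I_N$ is not empty. The last claim of the theorem is Proposition~\ref{prop:mu}.
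\end{proof}

Massey products are invariant under isotopy, so the quantum Massey products can be computed in any minimal model.

\begin{corollary}\label{cor:massey}
Let $X$ be a compact K\"ahler manifold and let $r\in\{3,4,5\}$. Let $a_1,\dots,a_r$ be homogeneous quantum cohomology classes, with coefficients in $\Lambda$ or in any commutative $\Lambda$-algebra, whose consecutive quantum products $a_i*a_{i+1}$ vanish. Then the quantum Massey product $\langle a_1,\dots,a_r\rangle$ is defined and contains zero. In particular, every triple quantum Massey product vanishes modulo its indeterminacy.
\end{corollary}

\begin{proof}
In the model of Theorem~\ref{thm:model}, we have $m_1=m_3=m_4=m_5=0$. So the classes $a_i$, with all other entries equal to zero, form a defining system. Its value is $\pm m_r(a_1,\dots,a_r)=0$.
\end{proof}

\begin{corollary}
Two compact K\"ahler manifolds with isomorphic genus zero Gromov--Witten theories, that is, with an isomorphism of their cohomology over the Novikov ring which preserves all the operations $\GW$, have isomorphic minimal models of their quantum $A_\infty$-algebras.
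\end{corollary}

\begin{proof}
The classes $\mu_k$ do not depend on the manifold.
\end{proof}

\begin{remark}
The first possible obstruction to the $A_\infty$-formality of $X$ is the Hochschild class of $\GW(\mu_6)$, for a single universal class $\mu_6\in H_4(\overline{\mathcal M}_{0,7})$. The examples of \cite{EL} indicate that the higher $\mu_k$ cannot all be removed by a gauge transformation. We have not computed them.
\end{remark}

\begin{thebibliography}{FOOO}

\bibitem[CT]{CT} W.-Y. Chuang and Y.-J. Tseng, \emph{BV-algebras on stable graphs and the gluing identities of cohomological field theories}, arXiv:2612.46324.

\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{Formality of hypercommutative algebras of K\"ahler and Calabi--Yau manifolds}, arXiv preprint, 2023.

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975), 245--274.

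\bibitem[DR]{DR} V. Dolgushev and C. Rogers, \emph{A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras}, J. Algebra 430 (2015), 260--302.

\bibitem[DSV]{DSV} V. Dotsenko, S. Shadrin and B. Vallette, \emph{Pre-Lie deformation theory}, Mosc. Math. J. 16 (2016), 505--543.

\bibitem[EL]{EL} J. D. Evans and Y. Lekili, \emph{Generating the Fukaya categories of Hamiltonian $G$-manifolds}, J. Amer. Math. Soc. 32 (2019), 119--162.

\bibitem[Fu97]{Fu97} K. Fukaya, \emph{Morse homotopy and its quantization}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 409--440.

\bibitem[Fu10]{Fu10} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010), 521--590.

\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer, 2020.

\bibitem[FO]{FO} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999), 933--1048.

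\bibitem[GNPR]{GNPR} F. Guill\'en Santos, V. Navarro, P. Pascual and A. Roig, \emph{Moduli spaces and formal operads}, Duke Math. J. 129 (2005), 291--335.

\bibitem[HH]{HH} A. Hirschi and K. Hugtenburg, \emph{Open-closed Deligne--Mumford field theories: construction}, arXiv:2605.03521.

\bibitem[Ke]{Ke} S. Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992), 545--574.

\bibitem[LV]{LV} J.-L. Loday and B. Vallette, \emph{Algebraic operads}, Springer, 2012.

\bibitem[Me]{Me} R. B. Melrose, \emph{Calculus of conormal distributions on manifolds with corners}, Int. Math. Res. Not. (1992), no.~3, 51--61.

\bibitem[RRS]{RRS} J. Robbin, Y. Ruan and D. Salamon, \emph{The moduli space of regular stable maps}, Math. Z. 259 (2008), 525--574.

\bibitem[Ru]{Ru} Y. Ruan, \emph{Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. 23 (1999), 161--231.

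\bibitem[RT]{RT} Y. Ruan and G. Tian, \emph{Bott-type symplectic Floer cohomology and its multiplication structures}, Math. Res. Lett. 2 (1995), 203--219.

\bibitem[Si]{Si} B. Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier 49 (1999), 1743--1795.

\end{thebibliography}

\end{document}
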